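\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amssymb}
\usepackage[textwidth=160mm,textheight=238mm,centering]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pk}{pk}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\gr}{\mathsf g}

\begin{document}
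\title[Dimension drop for invariant random graphs]{Dimension drop for harmonic measures of percolation clusters and Voronoi tessellations in Gromov hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For Bernoulli percolation on any Cayley graph of a nonelementary hyperbolic group and any $p_c<p<1$, we prove that the harmonic measure of an infinite cluster has strictly smaller Hausdorff dimension than the limit set of that cluster. For Poisson--Voronoi tessellations of any intensity in any rank one symmetric space, we prove that the harmonic measure has strictly smaller dimension than the boundary. The second conclusion extends to insertion tolerant point processes, deletion tolerant percolations and i.i.d.\ conductances, under the hypotheses of Sakamoto's dimension formula.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
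Let $X$ be a proper Gromov hyperbolic space with base point $o$. We measure Hausdorff dimension in $\partial X$ with the quasi-metric $\rho(\xi,\eta)=e^{-(\xi|\eta)_o}$. If $X$ is a Cayley graph or a rank one symmetric space, then $\dim\partial X$ equals the exponential volume growth rate $v$ of $X$ \cite{Coo93}.

Consider a random graph in $X$ with a group-invariant law, on which the random walk has entropy $h$ and speed $l>0$. The walk converges to a point of $\partial X$, and the law of this point given the graph is the \emph{harmonic measure} $\nu_\omega$. For percolation clusters, random conductances and Delaunay graphs, Sakamoto \cite{Sak24} proved that $\nu_\omega$ is exact dimensional with
\[
\dim\nu_\omega=\frac hl .
\]
This number is at most the dimension of the limit set of the graph, and hence at most $v$. One speaks of \emph{dimension drop} when such an inequality is strict. The model result is that of Lyons, Pemantle and Peres \cite{LPP95} for Galton--Watson trees. Since $h$ and $l$ can rarely be computed, the formula alone does not decide whether the dimension drops. In this paper we add the strict inequality to the formula in all three settings of \cite{Sak24}.

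\subsection{Invariant percolations}
Let $X$ be a Cayley graph of a nonelementary hyperbolic group $\Gamma$. For a bond configuration $\omega$, let $C_\omega(1)$ be the cluster of the identity and let $\Omega_1$ be the event that it is infinite. Let $\Lambda(C_\omega(1))$ be the set of its accumulation points in $\partial X$, and let $\nu_\omega$ be the harmonic measure of the simple random walk on $C_\omega(1)$ started at $1$.

\begin{theorem}\label{thm:bernoulli}
Let $\mu_p$ be Bernoulli bond percolation on $X$ with $p_c<p<1$. Then, for $\mu_p$-almost every $\omega\in\Omega_1$,
\[
\dim\nu_\omega=\frac hl<\dim\Lambda(C_\omega(1)).
\]
\end{theorem}

This answers \cite[Question 1.5]{Sak24} for Bernoulli percolation, in the uniqueness and nonuniqueness phases alike. The comparison with the whole boundary requires no independence. A percolation $\mu$ is \emph{deletion tolerant} if, for each edge $e$, the law of $\omega\setminus\{e\}$ is absolutely continuous with respect to $\mu$.

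\begin{theorem}\label{thm:perc}
Let $\mu$ be an ergodic $\Gamma$-invariant percolation on $X$ with $\mu(\Omega_1)>0$, whose infinite clusters are indistinguishable and carry a simple random walk of positive speed. If $\mu$ is deletion tolerant, then
\begin{equation}\label{eq:superexp}
\sup_{n\ge0}\ e^{-nh/l}\,\E_\mu\bigl[\#(C_\omega(1)\cap B_X(1,n))\bigr]=\infty .
\end{equation}
In particular, $\dim\nu_\omega=h/l<\dim\partial X$ for $\mu$-almost every $\omega\in\Omega_1$.
\end{theorem}

By \cite{LS99} and \cite[Theorem 4.4]{BLS99}, the hypotheses hold for every ergodic invariant percolation of finite energy that has an infinite cluster. Examples are the percolating free and wired random-cluster measures with $q\ge1$ and $p<1$. Theorem \ref{thm:rcm} is the analogue for i.i.d.\ conductances.

Deletion tolerance cannot be dropped, as the case $p=1$ on a regular tree shows. Nor can it be replaced by insertion tolerance (Remark \ref{rem:sharp}).

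\subsection{Invariant Voronoi tessellations}
Now let $X$ be a rank one Riemannian symmetric space of noncompact type, and let $G$ be its isometry group or the identity component of that group. The \emph{Delaunay graph} $\cG_\omega$ of a locally finite set $\omega\subset X$ joins two points when their Voronoi cells meet. A point process $\mu$ is \emph{insertion tolerant} \cite{HS13} if adding an independent uniform point of any set of finite positive volume yields a law absolutely continuous with respect to $\mu$.

\begin{theorem}\label{thm:pp}
Let $\mu$ be an ergodic, $G$-invariant, insertion tolerant point process on $X$ of finite positive intensity. Suppose that its Palm measure $\mu_o$ satisfies
\begin{equation}\label{eq:moments}
\E_{\mu_o}[\deg(o)\log\deg(o)]<\infty,\qquad \E_{\mu_o}\Bigl[\sum_{x\sim o}d(o,x)\Bigr]<\infty,
\end{equation}
where degrees and adjacency refer to $\cG_\omega$. Then, for $\mu_o$-almost every $\omega$, the harmonic measure of the simple random walk on $\cG_\omega$ is exact dimensional and
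\[
\dim\nu_\omega=\frac hl<\dim\partial X .
\]
\end{theorem}

Poisson processes are ergodic and insertion tolerant, and they satisfy \eqref{eq:moments} by \cite[Section 3]{Paq18}. We obtain the following.

\begin{corollary}\label{cor:poisson}
Dimension drop holds for the Poisson--Delaunay graph of every intensity in every rank one symmetric space of noncompact type. In particular, in $\mathbb H^d$ with $d\ge2$ we have $\dim\nu_\omega<d-1$ almost surely.
\end{corollary}

\subsection{Outline of the proof}
Put $s=h/l$, and suppose that the expected size of the cluster in a ball of radius $T$ is $O(e^{sT})$. This is the case if $s=v$. We reach a contradiction in three steps.

First, we show that $\nu_\omega(B_\rho(\xi,r))$ is comparable to $r^s$, with probability bounded below, at every small scale $r$. Otherwise the position of the walk at time $n$ could be described with fewer than $hn$ nats.

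Second, we use a quantile of the ratios $\nu_\omega(B_\rho(\xi,r))/r^s$, taken over the scales $r$, to normalize $\nu_\omega\otimes\nu_\omega$. This produces an equivariant measure on $\partial X\times\partial X$ that depends only on the measure class of $\nu_\omega$. By ergodicity it is proportional to the Na\"im current, which is the intensity of the endpoints of bilateral random walk paths.

Third, a suitable finite change of the graph alters the Na\"im current in a way that the measure class cannot account for.

For Theorem \ref{thm:bernoulli} we also show, by a second moment argument, that the expected size of a Bernoulli cluster in a ball of radius $T$ is $O(e^{T\dim\Lambda})$.

\subsection{Related works and open questions}
Benjamini, Paquette and Pfeffer \cite{BPP18} conjectured that the Poisson--Delaunay harmonic measure in $\mathbb H^2$ is singular. Carrasco, Lessa and Paquette \cite{CLP17} proved dimension drop in $\mathbb H^d$ for sufficiently small intensities. The closest earlier result is due to Sakamoto \cite{Sak26b}, who proved singularity in $\mathbb H^d$ for all intensities. Corollary \ref{cor:poisson} implies both of these statements; note that a singular measure may well have full dimension. For percolation, Theorem \ref{thm:bernoulli} on a regular tree follows from \cite{LPP95}, and continuity of $h/l$ in $p$ was proved in \cite{Sak26a}.

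For finitely supported walks on hyperbolic groups, singularity and dimension drop are equivalent \cite{BHM11}, and both hold for word metrics unless the group is virtually free \cite{GMM18}. That equivalence rests on Ancona's inequalities, which are not available for percolation clusters or Delaunay graphs.

We take from \cite{Sak26b} the idea of identifying the Na\"im current by ergodicity and then contradicting the identification by finite insertions and trace forms. There, as in \cite{KT26}, the Na\"im current is compared with the Liouville current under the assumption of absolute continuity. Our first two steps replace this assumption by a growth bound and need no reference measure, which is what allows us to treat random limit sets. They draw on a standard likelihood ratio bound from information theory \cite{AC88}, on the average densities of Bedford and Fisher \cite{BF92}, and on Furman's use of a supremum to make a current invariant \cite{Fur02}. The estimate for limit sets combines a construction in the style of Bishop and Jones \cite{BJ97} with Lyons' method for percolation on trees \cite[Chapter 5]{LP16}. Related dimension computations appear in \cite{Lal01,HP24}.

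Our method leaves two questions open.

\begin{question}
Does Theorem \ref{thm:bernoulli} hold for all percolations in Theorem \ref{thm:perc}?
\end{question}

\begin{question}
Our proof gives no explicit gap. How does $d-1-\dim\nu_\omega$ behave in Corollary \ref{cor:poisson} as the intensity tends to infinity?
\end{question}

\subsection{Organization of the paper}
Section 2 sets up a common framework for the three models and recalls the Na\"im current. Section 3 carries out the three steps above in this framework. Sections 4, 5 and 6 apply the result to conductances, percolations and point processes.

\section{Preliminaries}

\subsection{Geometry}
From now on $(X,G,\vol)$ is of one of two types. Either $X=G=\Gamma$ is a nonelementary hyperbolic group with a word metric and counting measure, or $X$ and $G$ are as in Theorem \ref{thm:pp} and $\vol$ is Riemannian volume. We write $B_X(x,r)$ for closed balls. In both cases $\vol B_X(o,T)=O(e^{vT})$; for groups this is due to Coornaert \cite{Coo93}.

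The Gromov product $(a|b)_z=\frac12(d(a,z)+d(b,z)-d(a,b))$ is extended to $a,b\in X\cup\partial X$ as the lower limit of $(a'|b')_z$ when $a'\to a$ and $b'\to b$. We fix $\delta$ so large that the upper limit exceeds the lower limit by at most $\delta$, and that
\begin{equation}\label{eq:hyp}
(a|c)_z\ge\min\{(a|b)_z,(b|c)_z\}-\delta\qquad(a,b,c\in X\cup\partial X).
\end{equation}
The product is $1$-Lipschitz in each argument lying in $X$, including $z$. Passing to the limit in an identity for points of $X$, we get
\begin{equation}\label{eq:base}
\bigl|(\xi|\eta)_z-(\xi|\eta)_o-d(o,z)+(\xi|z)_o+(\eta|z)_o\bigr|\le3\delta
\end{equation}
for distinct $\xi,\eta\in\partial X$. We parametrize boundary balls by logarithmic scale:
\[
B_z(\xi,t)=\{\eta\in\partial X:(\xi|\eta)_z>t\}.
\]
The Besicovitch covering theorem may fail in $\partial X$, so we use the following weak form of Lebesgue differentiation.

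\begin{lemma}\label{lem:diff}
Let $\nu$ be a finite measure on $\partial X$, $f\in L^1(\nu)$ and $z\in X$. For $\nu$-almost every $\xi$ and every $\epsilon>0$, the set of $t\ge0$ such that
\[
\int_{B_z(\xi,t)}|f-f(\xi)|\,d\nu>\epsilon\,\nu(B_z(\xi,t))
\]
has density zero.
\end{lemma}

\begin{proof}
Put $a=2\delta+1$. If $B_z(\xi',t')$ meets $B_z(\xi,t)$ and $t'\ge t-1$, then $B_z(\xi',t')\subset B_z(\xi,t-a)$ by \eqref{eq:hyp}. The Vitali selection argument therefore shows that the maximal function $\sup_{t\ge0}\nu(B_z(\xi,t-a))^{-1}\int_{B_z(\xi,t)}|f|\,d\nu$ is of weak type $(1,1)$. Approximating $f$ by continuous functions, we obtain, for almost every $\xi$,
\begin{equation}\label{eq:weakdiff}
\int_{B_z(\xi,t)}|f-f(\xi)|\,d\nu=o\bigl(\nu(B_z(\xi,t-a))\bigr)\qquad(t\to\infty).
\end{equation}

Let $\varphi(t)=-\log\nu(B_z(\xi,t))$. Since $X$ grows at most exponentially, there is $A$ such that for each $n\ge1$ the boundary is a union of at most $e^{An}$ Borel sets, each contained in $B_z(\xi,n)$ for all of its points $\xi$. Hence $\varphi(n)\ge(A+1)n$ on a set of measure at most $e^{-n}$, and $\varphi(t)=O(t)$ almost everywhere. As $\varphi$ is nondecreasing, $\int_0^N(\varphi(t)-\varphi(t-a))\,dt=O(N)$. So the set of $t$ with $\varphi(t)-\varphi(t-a)>L$ has upper density $O(1/L)$. Combine this with \eqref{eq:weakdiff} and let $L\to\infty$.
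\end{proof}

\subsection{Invariant random networks}
A \emph{network} $H$ is a graph with a locally finite vertex set $V(H)\subset X$, finite degrees, no finite components, and conductances $c(xy)>0$ on its edges. We put $c(xy)=0$ for non-edges, $c(x)=\sum_yc(xy)$ and $p(x,y)=c(xy)/c(x)$. Let $P_x$ be the law of a bilateral path $(x_n)_{n\in\Z}$ whose two halves are independent $p$-walks from $x_0=x$. By reversibility, the measure $\mathbf P_H=\sum_xc(x)P_x$ is invariant under the time shift $\sigma$.

Let $\mu$ be the law of a $G$-invariant random network $\omega$. Fix a bounded set $U\subset X$ of volume one, and define a probability measure $\PP$ on pairs $(\omega,(x_n))$ by
\[
\E[F]=\frac1Z\,\E_\mu\sum_{x\in V(\omega)\cap U}c(x)\int F(\omega,\cdot)\,dP_x,\qquad Z=\E_\mu\sum_{x\in V(\omega)\cap U}c(x).
\]

\begin{definition}
We call $\mu$ \emph{admissible} if the following hold.
\begin{itemize}
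\item $0<Z<\infty$ and $\E[d(x_0,x_1)]<\infty$.
\item On the $\sigma$-algebra of $G$-invariant events, the shift preserves $\PP$ and is ergodic.
\item There are constants $l>0$ and $h<\infty$ such that, $\PP$-almost surely, $d(x_0,x_n)/n\to l$ and $-\frac1n\log p^n(x_0,x_n)\to h$.
\end{itemize}
\end{definition}

A $G$-invariant property holds $\PP$-almost surely if and only if, for $\mu$-almost every $\omega$, it holds $P_x$-almost surely for all vertices $x$. For admissible $\mu$ we have $d(x_n,x_{n+1})=o(n)$. By Kaimanovich's tracking theorem \cite[Section 7]{Kai00}, $x_{\pm n}$ then converges to a point $\xi^\pm\in\partial X$, and lies within $o(n)$ of the point at distance $ln$ on a ray from $x_0$ to $\xi^\pm$.

Let $\nu_x$ be the law of $\xi^+$ under $P_x$. The measures $\nu_x$ for $x$ in a component $C$ are mutually equivalent. We write $\nu_C$ for any one of them.

\begin{theorem}[{\cite[Sections 4--6]{Sak24}}]\label{thm:input}
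The following random networks are admissible, and almost surely all their harmonic measures are exact dimensional of dimension $h/l$.
\begin{itemize}
\item A Cayley graph of $\Gamma$ with ergodic invariant conductances in a compact subset of $(0,\infty)$.
\item The union of the infinite clusters of an ergodic invariant percolation with $\mu(\Omega_1)>0$, indistinguishable infinite clusters and positive speed. Here $h>0$.
\item The Delaunay graph of an ergodic invariant point process of finite positive intensity on a rank one symmetric space, under \eqref{eq:moments}.
\end{itemize}
In the last two cases all conductances equal one.
\end{theorem}

\begin{remark}
Ergodicity is stated in \cite{Sak24} for the one-sided shift, of which ours is the natural extension. For point processes, \cite[Theorem 1.3]{Sak24} also assumes a tail bound for $\#(\omega\cap B_X(o,n))$. It is used only in \cite[Lemma 6.20]{Sak24}, to ensure that for some $\alpha$ this number is almost surely at most $\alpha^n$ for large $n$. That conclusion is automatic. Indeed, finite intensity and the Borel--Cantelli lemma give $\limsup\frac1n\log\#(\omega\cap B_X(o,n))\le v$ almost surely. This event is $G$-invariant, so it has full Palm measure.
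\end{remark}

\begin{lemma}\label{lem:nonatomic}
Let $\mu$ be admissible. Almost surely $\xi^-\ne\xi^+$, the measures $\nu_x$ have no atoms, and every component contains an edge $ab$ with $\nu_a\ne\nu_b$.
\end{lemma}

\begin{proof}
We argue as in \cite[Section 2]{Sak26a}. If $\xi^-=\xi^+$, then tracking gives $d(x_{-n},x_n)=o(n)$. But $d(x_{-n},x_n)$ has the law of $d(x_0,x_{2n})$, so this event is null. Since $\xi^-$ and $\xi^+$ are independent with law $\nu_x$ under $P_x$, there are no atoms. Finally, $\nu_{x_n}(A)\to\one_A(\xi^+)$ for Borel $A$ by martingale convergence. If $\nu_x$ were constant on a component, it would therefore be a Dirac mass.
\end{proof}

\subsection{Na\"im currents}
The construction below goes back to Silverstein \cite{Sil74}; we follow \cite[Section 3]{Sak26b}. Let $H$ be a network on which the walk converges to $\partial X$ almost surely. Restrict $\mathbf P_H$ to a Borel fundamental domain for $\sigma$, for instance to the paths that first attain their minimal distance to $o$ at time $0$. The image of this restriction under $(\xi^-,\xi^+)$ is the \emph{Na\"im current} $J_H$. Shift invariance shows that $J_H$ does not depend on the fundamental domain. Consequently $J_{gH}=g_*J_H$, and $J_H$ is the sum of the currents of the components of $H$.

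Let $F\subset V(H)$ be finite, and let $J_H^F$ be the part of $J_H$ coming from paths that visit $F$. For $x,y\in F$ put
\[
\gr(x,y)=\frac1{c(y)}\sum_{n\ge0}p^n(x,y),\qquad m_y(A)=c(y)P_y(\xi^+\in A,\ x_n\notin F\text{ for all }n\ge1).
\]
The matrix $\gr$ is symmetric. Decomposing at the last visit to $F$ gives the first formula below. Placing the time origin at the first visit to $F$ gives the second.
\begin{equation}\label{eq:JF}
\nu_x=\sum_{y\in F}\gr(x,y)m_y,\qquad J_H^F=\sum_{x\in F}m_x\otimes\nu_x=\sum_{x,y\in F}\gr(x,y)\,m_x\otimes m_y .
\end{equation}

\begin{lemma}\label{lem:current}
Let $\mu$ be admissible. Almost surely, for every component $C$, the current $J_C$ is $\sigma$-finite and equivalent to $\nu_C\otimes\nu_C$.
\end{lemma}

\begin{proof}
We have $m_y\le c(y)\nu_y$ and $J_C^F\uparrow J_C$ as $F$ exhausts $C$. Also $J_C^{\{x\}}=\nu_x\otimes\nu_x/\gr(x,x)$. This proves the equivalence.

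Fix $r>0$. For a path and a point $z\in X$, let $\beta_z(x)=(x|\xi^+)_z-(x|\xi^-)_z$. Let $W_z$ be the set of paths with
\[
(\xi^-|\xi^+)_z\le r,\qquad|\beta_z(x_0)|\le2d(x_0,x_1).
\]
The function $\beta_z$ is $2$-Lipschitz, and $\beta_z(x_n)\to\pm\infty$ as $n\to\pm\infty$. So every path satisfying the first condition has a shift in $W_z$, and $J_\omega\{(\xi|\eta)_z\le r\}\le\mathbf P_\omega(W_z)$.

Fix a path and a geodesic $\gamma$ from $\xi^-$ to $\xi^+$. The first condition puts $z$ within $r+O(\delta)$ of $\gamma$, and $\beta_{\gamma(t)}(x_0)=t_0-t+O(\delta)$ for some $t_0$. Hence the set of $z$ for which the path lies in $W_z$ has volume at most $A_r(1+d(x_0,x_1))$, where $A_r$ depends only on $r$ and $X$. The mass-transport principle for the unimodular group $G$ (see \cite{BS01,AM22}) gives
\[
\int_U\E_\mu[\mathbf P_\omega(W_z)]\,d\vol(z)=Z\,\E\bigl[\vol\{z:(x_n)\in W_z\}\bigr]<\infty .
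\]
The integrand on the left is constant in $z$. Thus $J_\omega\{(\xi|\eta)_o\le r\}<\infty$ almost surely, for every $r\in\N$. The diagonal is null by Lemma \ref{lem:nonatomic}.
\end{proof}

\section{General Estimates for Dimensions}

In this section $\mu$ is admissible and $s=h/l$. For a vertex $x$, let $\pk(x,T)$ be the largest cardinality of a set of vertices in the component of $x$ that lie in $B_X(x,T)$ and have mutual distances at least $1$. Comparing volumes gives the deterministic bound
\begin{equation}\label{eq:packing}
\pk(x,T)=O(e^{vT}).
\end{equation}
For a finite measure $\nu$ on $\partial X$, put
\[
u_t^z(\nu,\xi)=\log\nu(B_z(\xi,t))+st,
\]
and write $u_t$ for the random variable $u_t^{x_0}(\nu_{x_0},\xi^+)$.

\begin{definition}\label{def:rigid}
We call $\mu$ \emph{rigid} if there is a $\mu$-conull set $\Omega_0$, on which the conclusions of Lemmas \ref{lem:nonatomic} and \ref{lem:current} hold, with the following property. Whenever $C$ and $C'$ are components of networks in $\Omega_0$, possibly of different ones, and $\nu_C\ll\nu_{C'}$, we have
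\[
J_C=J_{C'}|_{S\times S},\qquad\text{where } S=\{d\nu_C/d\nu_{C'}>0\}.
\]
\end{definition}

We prove the following two theorems, and then show that rigidity restricts finite modifications.

\begin{theorem}\label{thm:scales}
Suppose that $\E[\pk(x_0,T)]\le Ae^{sT}$ for some $A$ and all $T\ge0$. Then there are $K,\theta>0$ such that
\begin{equation}\label{eq:tight}
\PP(|u_t|\le K)\ge\theta\quad\text{for all sufficiently large }t.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:rigid}
If \eqref{eq:tight} holds for some $K,\theta>0$, then $\mu$ is rigid.
\end{theorem}

Together with \eqref{eq:packing}, they give our criterion for dimension drop.

\begin{corollary}\label{cor:criterion}
If $\mu$ is admissible and not rigid, then $\sup_Te^{-sT}\E[\pk(x_0,T)]=\infty$. In particular, $h/l<v$.
\end{corollary}

\subsection{Scales of bounded density}

\begin{proof}[Proof of Theorem \ref{thm:scales}]
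\emph{Step 1: good times.} Call a vertex $y$ \emph{sparse} if $B_X(y,1)$ contains at most $R$ vertices. Call a time $n$ \emph{good} if $x_n$ is sparse and $(x_i|x_j)_{x_n}\le R$ for all $i\le n\le j$. Since $\xi^-\ne\xi^+$, we can fix $R$ such that $0$ is good with positive probability. By ergodicity, good times have positive density in both directions. Put $L_n=d(x_0,x_n)$. If $0\le n\le m$ and $n$ is good, then
\begin{equation}\label{eq:add}
d(x_n,x_m)-2R\le L_m-L_n\le d(x_n,x_m).
\end{equation}

Let $\Delta_n$ be the sum of the step lengths between the last good time $\le n$ and the first good time $>n$. Fix $D\ge1$ such that $\E[d(x_0,x_1)\one_{\{\Delta_0>D\}}]\le l/8$. A real number $t\ge0$ is a \emph{covered level} if $|L_n-t|\le D$ for some good $n\ge0$. In that case let $n(t)$ be the least such $n$.

Every large $t\le N$ lies in $[L_n,L_m]$ for two consecutive good times $n<m\le(1+o(1))N/l$. This interval has length at most $\Delta_n$, and $t$ is covered unless $\Delta_n>D$. Birkhoff's theorem therefore gives, almost surely,
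\begin{equation}\label{eq:covered}
\operatorname{Leb}\{t\in[0,N]:t\text{ is not covered}\}\le N/8+o(N).
\end{equation}
Each time equals $n(t)$ on a set of levels of measure at most $2D$. So for every integrable $G$-invariant $F\ge0$ we also have
\begin{equation}\label{eq:levels}
\int_{\{t\le N\text{ covered}\}}F\circ\sigma^{n(t)}\,dt\le\frac{2D}l\,\E[F]\,N+o(N).
\end{equation}

\emph{Step 2: a comparison kernel.} Put $D_1=2D+2R$ and $D_2=2D+R+\delta$. Fix a real number $\tau>D_1$ and let $T=\tau+D_2+\delta+1$. The constants $A_1,A_2,A_3$ below do not depend on $\tau$.

Let $Y(x,r)$ be the set of sparse vertices in the component of $x$ that lie in $B_X(x,r)$. Considering a maximal $1$-separated subset, we see that $\#Y(x,r)\le R\pk(x,r)$. For $y\in Y_x:=Y(x,T+D_1)$, define two shadows
\[
S(x,y)=\{\eta:(y|\eta)_x\ge T-D_2\},\qquad S'(x,y)=\{\eta:(y|\eta)_x\ge\tau-\delta\}.
\]
By \eqref{eq:hyp},
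\begin{equation}\label{eq:shadows}
S(x,y)\subset B_x(\xi,\tau)\subset S'(x,y)\qquad\text{for every }\xi\in S(x,y).
\end{equation}
If $S'(x,y)$ meets $S'(x,y')$, then $(y|y')_x\ge\tau-2\delta$. Hence $d(y,y')\le2(T-\tau+D_1+2\delta)$, a bound independent of $\tau$. Since the points of $Y_x$ are sparse, the sets $S'(x,y)$ have multiplicity at most a constant $A_1$. Thus
\[
q_1(x,y)=A_1^{-1}\nu_x(S'(x,y))\one_{Y_x}(y)
\]
has row sums at most one. So does $q_0(x,y)=w(x,y)/W(x)$, where
\[
w(x,y)=\sum_{k\ge1}2^{-k}e^{-skT}\one_{Y(x,kT+D_1)}(y),\qquad W(x)=1+\sum_yw(x,y).
\]
The growth hypothesis gives $\E[W(x_0)]\le1+RAe^{sD_1}=:A_2$.

Let $q=(q_0+q_1)/4$ and $Q(y)=\sum_{j\ge0}q^j(x_0,y)$, where $q^j$ is the $j$-th matrix power. Then $\sum_yQ(y)\le2$, so $\E[Q(x_n)/p^n(x_0,x_n)]\le2$. By the Borel--Cantelli lemma, $Q(x_n)\le n^2p^n(x_0,x_n)$ for large $n$. As $h=sl$, we get almost surely
\begin{equation}\label{eq:code}
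\log Q(x_n)\le-sL_n+o(n).
\end{equation}

\emph{Step 3: favorable levels.} Given $K$, call time $0$ \emph{exceptional} if $u_\tau\le K$ and $\xi^+\in S(x_0,y)$ for some $y\in Y_{x_0}$. Other exceptional times are defined by shifting. If $u_\tau<-K$ and $\xi^+\in S(x_0,y)$, then $\nu_{x_0}(S(x_0,y))\le e^{-K-s\tau}$ by \eqref{eq:shadows}. A union bound over such $y$ gives
\[
\PP(0\text{ is exceptional})\le\PP(|u_\tau|\le K)+e^{-K-s\tau}\E[\#Y_{x_0}]\le\PP(|u_\tau|\le K)+A_3e^{-K}.
\]
Put $\theta=l/(32D)$, and choose $K$, independently of $\tau$, such that
\begin{equation}\label{eq:K}
A_3e^{-K}\le\theta,\qquad\tfrac12(K-\log A_1)>\log8+\tfrac{2D}l\log A_2 .
\end{equation}

Suppose for a contradiction that $\PP(|u_\tau|\le K)<\theta$. Call a level $t$ \emph{favorable} if $t$ and $t+T$ are covered and $n(t)$ is not exceptional. By \eqref{eq:covered} and \eqref{eq:levels}, each of these three requirements excludes a subset of $[0,N-T]$ of measure at most $N/8+o(N)$. So for large $N$ the favorable levels in $[0,N-T]$ have measure at least $N/2$.

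Let $t$ and $t+kT$ be covered, where $k\ge1$ is an integer, and put $n=n(t)$ and $m=n(t+kT)$. Since $L_m-L_n\ge T-2D>2R$, \eqref{eq:add} forces $n<m$. It then gives $T-2D\le d(x_n,x_m)\le kT+D_1$. Hence
\begin{equation}\label{eq:idle}
q(x_n,x_m)\ge8^{-k}e^{-skT}/W(x_n).
\end{equation}
Suppose in addition that $k=1$ and $t$ is favorable. For $j\ge m$ we have
\[
(x_m|x_j)_{x_n}=d(x_n,x_m)-(x_n|x_j)_{x_m}\ge T-2D-R,
\]
so $\xi^+\in S(x_n,x_m)$. As $n$ is not exceptional, $u_\tau\circ\sigma^n>K$. By \eqref{eq:shadows}, $q_1(x_n,x_m)\ge e^{K-sT}/A_1$. Thus in this case \eqref{eq:idle} holds with an extra factor $e^K/A_1$ on the right.

\emph{Step 4: conclusion.} For $r\in[0,T)$, let $t_1<\dots<t_j$ be the covered levels in $[0,N]\cap(r+T\Z)$. Let $f(r)$ be the number of favorable levels in $[0,N-T]\cap(r+T\Z)$. If $j\ge1$, we bound $Q(x_{n(t_j)})$ from below by the weight of the chain $x_0,x_{n(t_1)},\dots,x_{n(t_j)}$. Its first step also satisfies \eqref{eq:idle}, with $k=\lfloor t_1/T\rfloor+1$, because $L_{n(t_1)}\le t_1+D$. We obtain
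\[
\log Q(x_{n(t_j)})\ge-st_j-\frac NT\log8-\sum_{i=1}^j\log W(x_{n(t_i)})+(K-\log A_1)f(r)-O(1),
\]
where $O(1)$ is uniform in $r$ and $N$. By \eqref{eq:code}, the left side is at most $-st_j+o(N)$, uniformly in $r$. Therefore
\[
(K-\log A_1)f(r)\le\frac NT\log8+\sum_{i=1}^j\log W(x_{n(t_i)})+o(N).
\]
This is trivially true when $j=0$. Integrate over $r\in[0,T)$ and apply \eqref{eq:levels} to $\log W(x_0)$, whose mean is at most $\log A_2$. The result is
\[
(K-\log A_1)\frac N2\le N\log8+\frac{2D}lN\log A_2+o(N),
\]
which contradicts \eqref{eq:K}. Hence $\PP(|u_\tau|\le K)\ge\theta$ for every $\tau>D_1$.
\end{proof}

\subsection{A current attached to a measure class}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
\emph{Step 1: a quantile of the density.} For $N\in\N$ and $a\in\R$, let
\[
\pi_N^z(\nu,\xi;a)=\frac1N\operatorname{Leb}\{t\in[0,N]:u_t^z(\nu,\xi)\le a\}.
\]
Consider the pair of random variables $\pi_N^{x_0}(\nu_{x_0},\xi^+;a)$ with $a=-K-1$ and $a=K$. Along a subsequence, this pair converges weakly in $L^2(\PP)^2$ to some $(f^-,f^+)$. By \eqref{eq:tight}, $\E[f^+-f^-]\ge\theta$. Mazur's lemma provides finite convex combinations $\bar\pi_j=\sum_{N\ge j}\alpha_{jN}\pi_N$, with deterministic coefficients, along which the pair converges to $(f^-,f^+)$ almost surely. Choose $\beta\in(0,1)$ with $\PP(f^-<\beta<f^+)>0$.

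With these coefficients fixed, define for \emph{every} finite measure $\nu$, every $\xi$ and every $z$
\[
\Phi^z(\nu,\xi)=\inf\Bigl\{a\in\R:\limsup_{j\to\infty}\bar\pi_j^z(\nu,\xi;a)>\beta\Bigr\}\in[-\infty,\infty].
\]
This function is Borel and satisfies $\Phi^{gz}(g_*\nu,g\xi)=\Phi^z(\nu,\xi)$. With positive probability, $\Phi^{x_0}(\nu_{x_0},\xi^+)$ lies in $[-K-1,K]$.

Ces\`aro averages are asymptotically unaffected by translations and by sets of density zero. This yields a comparison rule: if $u_t^z(\nu,\xi)\le u_{t+b}^{z'}(\nu',\xi)+a$ for all $t$ outside a set of density zero, then $\Phi^z(\nu,\xi)\le\Phi^{z'}(\nu',\xi)+a$. We use the rule three times.

First, $B_z(\xi,t)\subset B_{z'}(\xi,t-d(z,z'))$, so
\begin{equation}\label{eq:lip}
\Phi^z(\nu,\xi)\le\Phi^{z'}(\nu,\xi)+s\,d(z,z').
\end{equation}

Second, put $b_\xi(z)=d(o,z)-2(\xi|z)_o-4\delta$. If $t>d(o,z)$ and $\eta\in B_o(\xi,t)$, then $(\eta|z)_o\le(\xi|z)_o+\delta$ by \eqref{eq:hyp}. Then \eqref{eq:base} gives $\eta\in B_z(\xi,t+b_\xi(z))$. Hence
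\begin{equation}\label{eq:conf}
\Phi^z(\nu,\xi)\ge\Phi^o(\nu,\xi)+s\,b_\xi(z).
\end{equation}

Third, let $0\le f\in L^1(\nu)$. For $\nu$-almost every $\xi$ with $f(\xi)>0$,
\begin{equation}\label{eq:density}
\Phi^z(f\nu,\xi)=\Phi^z(\nu,\xi)+\log f(\xi)\qquad\text{for all }z\in X.
\end{equation}
This follows from Lemma \ref{lem:diff} for $z$ in a countable dense set, and then from \eqref{eq:lip} for all $z$.

By \eqref{eq:lip} and \eqref{eq:density}, the event that $\Phi^{x_0}(\nu_{x_0},\xi^+)$ is finite is shift invariant modulo null sets. It has positive probability, so it has probability one.

\emph{Step 2: the current.} For distinct points $\xi,\eta$ at which $\Phi^o(\nu,\cdot)$ is finite, let
\[
\Psi(\nu;\xi,\eta)=\inf_{z\in X}\bigl(\Phi^z(\nu,\xi)+\Phi^z(\nu,\eta)\bigr).
\]
By \eqref{eq:base}, $b_\xi(z)+b_\eta(z)\ge-2(\xi|\eta)_o-14\delta$ for all $z$. So \eqref{eq:conf} shows that $\Psi$ is finite. It is $G$-invariant, and it is Borel by \eqref{eq:lip}. For each component $C$ of almost every $\omega$, we may therefore define
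\[
M_C=e^{-\Psi(\nu_C;\,\cdot\,,\,\cdot\,)}\,\nu_C\otimes\nu_C .
\]
This measure is $\sigma$-finite and equivalent to $\nu_C\otimes\nu_C$. By \eqref{eq:density}, it does not depend on the representative $\nu_C$, so $M_{gC}=g_*M_C$. Moreover, \eqref{eq:density} is a deterministic statement, valid for every $\nu$ and $f$. It therefore applies to components $C,C'$ of different networks, and gives
\begin{equation}\label{eq:local}
M_C=M_{C'}|_{\{f>0\}\times\{f>0\}}\qquad\text{whenever }\nu_C=f\nu_{C'}.
\end{equation}

\emph{Step 3: ergodicity.} By Lemma \ref{lem:current}, the density $j_C=dJ_C/dM_C$ takes values in $(0,\infty)$. Choose a version that is jointly measurable in all variables, and let $C$ be the component of $x_0$. The random variable $j_C(\xi^-,\xi^+)$ is shift invariant. It also agrees almost surely with a $G$-invariant function, since by martingale convergence
\[
\arctan j_C(\xi^-,\xi^+)=\lim_{n\to\infty}\int\arctan j_C\ d(\nu_{x_{-n}}\otimes\nu_{x_n}),
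\]
and the integrals do not depend on the version. By ergodicity it equals a constant $c_0\in(0,\infty)$. Thus $J_C=c_0M_C$ for all components of all networks in a conull set. Rigidity now follows from \eqref{eq:local}.
\end{proof}

\subsection{Finite modifications}
Let $C$ and $C'$ be connected networks with conductances $c$ and $c'$, and let $a,b\in V(C)$. We say that $C'$ \emph{reinforces $C$ at $(a,b)$} if $V(C)\subset V(C')$, the two networks differ in finitely many vertices and conductances, and there is $\kappa>0$ such that
\begin{equation}\label{eq:reinforce}
\mathcal D(f):=\sum_{\{x,y\}}\bigl(c'(xy)-c(xy)\bigr)\bigl(f(x)-f(y)\bigr)^2\ge\kappa\bigl(f(a)-f(b)\bigr)^2
\end{equation}
for all $f\colon V(C')\to\R$. Some conductances are allowed to decrease.

\begin{proposition}\label{prop:modify}
Let $\mu$ be rigid, let $\Omega_0$ be as in Definition \ref{def:rigid}, and let $\omega,\omega'\in\Omega_0$. Let $C'$ be a component of $\omega'$.
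\begin{itemize}
\item[(i)] If $C'$ reinforces a component $C$ of $\omega$ at $(a,b)$, then $\nu_a=\nu_b$ both in $C$ and in $C'$.
\item[(ii)] $C'$ cannot be obtained by joining two distinct components of $\omega$ with a single edge.
\end{itemize}
\end{proposition}

\begin{proof}
In (i), let $H=C$. In (ii), suppose that $C'$ is obtained by joining $C_1\ni a$ and $C_2\ni b$ with the edge $ab$, and let $H=C_1\cup C_2$. Let $F'\subset V(C')$ be a finite set containing $a$, $b$, all new vertices, and the endpoints of all modified edges. Put $F=F'\cap V(H)$. We apply \eqref{eq:JF} to $(H,F)$ and, with primes, to $(C',F')$.

The edges with an endpoint outside $F'$ are the same in both networks. Hence $m'_y=m_y$ for $y\in F$, $m'_y=0$ for $y\in F'\setminus F$, and the paths avoiding $F'$ contribute the same $\sigma$-finite measure to $J_H$ and to $J_{C'}$.

Let $P_F$ be the first-return kernel of the walk on $H$ to $F$. Then $\gr^{-1}=\operatorname{diag}(c)(I-P_F)$. This matrix is symmetric, diagonally dominant and invertible, hence positive definite. Separating the first step shows that its quadratic form is
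\[
\cE(f)=\sum_{\{x,y\}\subset F}c(xy)(f(x)-f(y))^2+\sum_{x\in F,\ z\notin F}c(xz)f(x)\bigl(f(x)-\hat f(z)\bigr).
\]
Here $\hat f(z)$ is the expected value of $f$ at the first visit to $F$ of the walk from $z$, counted as zero if there is no visit. The second sum is the same for both networks. Therefore
\begin{equation}\label{eq:forms}
\cE'(f)=\cE(f|_F)+\mathcal D(f)\qquad(f\colon F'\to\R).
\end{equation}

(i) All entries of $\gr$ and $\gr'$ are positive, so $\nu_C$ and $\nu_{C'}$ are both equivalent to $\sum_ym_y$. Rigidity gives $J_C=J_{C'}$, and hence $J_C^F=J_{C'}^{F'}$. For a Borel set $A\subset\partial X$, \eqref{eq:JF} gives
\[
J_C^F(A\times A)=\max_{f\colon F\to\R}\Bigl(2\sum_{y\in F}m_y(A)f(y)-\cE(f)\Bigr),
\]
and the unique maximizer is $f(x)=\nu_x(A)$. The same holds for $C'$, with maximizer $f'(x)=\nu'_x(A)$. By \eqref{eq:forms},
\[
J_{C'}^{F'}(A\times A)=\Bigl(2\sum_{y\in F}m_y(A)f'(y)-\cE(f'|_F)\Bigr)-\mathcal D(f').
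\]
The two maxima are equal and $\mathcal D\ge0$. It follows that $\mathcal D(f')=0$ and $f'|_F=f$. By \eqref{eq:reinforce}, $\nu_a(A)=\nu'_a(A)=\nu'_b(A)=\nu_b(A)$.

(ii) Take $F=F'=\{a,b\}$. Then $\gr$ is diagonal, so \eqref{eq:JF} shows that $\nu_{C'}$ is equivalent to $\nu_a+\nu_b$. Let $e=\one_a-\one_b$. By \eqref{eq:forms}, $\gr'^{-1}=\gr^{-1}+c'(ab)\,ee^{\top}$. Inverting this rank one perturbation gives $\gr'=\gr-\kappa(\gr e)(\gr e)^\top$ for some $\kappa>0$. By \eqref{eq:JF},
\[
J_{C_1}+J_{C_2}=J_{C'}+\kappa(\nu_a-\nu_b)\otimes(\nu_a-\nu_b).
\]
By rigidity, $J_{C_i}=J_{C'}|_{S_i\times S_i}$ with $S_i=\{d\nu_{C_i}/d\nu_{C'}>0\}$. Restrict the last display to $(S_1\setminus S_2)^2$ and cancel the $\sigma$-finite measure $J_{C'}$. This gives $\nu_a(S_1\setminus S_2)=0$. Likewise $\nu_b(S_2\setminus S_1)=0$, so both $S_1$ and $S_2$ are $\nu_{C'}$-conull. The display now reads $J_{C'}=\kappa(\nu_a-\nu_b)^{\otimes2}$. The right side has total mass zero, contrary to Lemma \ref{lem:current}.
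\end{proof}

\section{Invariant Random Conductance Models}

We begin the applications with the simplest case, where a modification does not change the underlying graph.

\begin{theorem}\label{thm:rcm}
Give the edges of a Cayley graph $X$ of a nonelementary hyperbolic group i.i.d.\ conductances, whose law is compactly supported in $(0,\infty)$ and is not a point mass. Then $\dim\nu_\omega=h/l<\dim\partial X$ almost surely.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:input} and Corollary \ref{cor:criterion}, it suffices to exclude rigidity. Suppose the model is rigid. By Fubini's theorem, for almost every $\omega\in\Omega_0$ and every edge $ab$, there is $\omega'\in\Omega_0$ that differs from $\omega$ exactly on $ab$. One of these two networks reinforces the other at $(a,b)$. Proposition \ref{prop:modify}(i) gives $\nu_a=\nu_b$ in $\omega$ for every edge $ab$, contrary to Lemma \ref{lem:nonatomic}.
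\end{proof}

\section{Invariant Percolations}

\subsection{Deletion tolerant percolations}

\begin{proof}[Proof of Theorem \ref{thm:perc}]
We identify a configuration with the network formed by its infinite clusters. Suppose that $\mu$ is rigid. By deletion tolerance, we can choose $\omega\in\Omega_0\cap\Omega_1$ such that $\omega\setminus\{e\}\in\Omega_0$ for every edge $e$. Let $C'=C_\omega(1)$. By Lemma \ref{lem:nonatomic}, $C'$ has an edge $e=ab$ with $\nu_a\ne\nu_b$. Each of the three possibilities for $C'\setminus\{e\}$ leads to a contradiction.
\begin{itemize}
\item If it is connected, then $C'$ reinforces it at $(a,b)$, and Proposition \ref{prop:modify}(i) gives $\nu_a=\nu_b$.
\item It cannot have two infinite components, by Proposition \ref{prop:modify}(ii).
\item If it has a finite component, say that of $a$, then the walk on $C'$ from $a$ visits $b$ almost surely. Again $\nu_a=\nu_b$.
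\end{itemize}
So $\mu$ is not rigid. On $\Omega_1$ we have $\pk(1,T)=\#(C_\omega(1)\cap B_X(1,T))$, and the law of $\omega$ under $\PP$ has bounded density with respect to $\mu$. The theorem follows from Corollary \ref{cor:criterion} and Theorem \ref{thm:input}.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $\Gamma=F_2\times\Z/2\Z$, generated by all nontrivial elements whose first coordinate has length at most one. Keep every edge that changes the first coordinate, and keep the other edges independently with probability $1/2$. This percolation is ergodic, insertion tolerant and connected. The first coordinate of the walk is a time change of the simple random walk on $F_2$. Hence $\dim\nu_\omega=\log3=\dim\partial X$.
\end{remark}

\subsection{Limit sets of Bernoulli clusters}
Let $p>p_c$. The dimension of the limit set of a cluster is a Borel and $\Gamma$-invariant function of the cluster. By ergodicity and indistinguishability \cite{LS99}, $\dim\Lambda(C_\omega(1))$ equals a constant $D_p$ almost surely on $\Omega_1$. Write $|x|=d(1,x)$ and $\tau(x)=\mu_p(x\in C_\omega(1))$. Gromov products in this subsection are based at $1$.

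\begin{proposition}\label{prop:limitset}
There is $A<\infty$ such that $\sum_{|x|=n}\tau(x)\le Ae^{D_pn}$ for all $n$.
\end{proposition}

In view of \eqref{eq:superexp}, it matters that the prefactor is constant and not merely subexponential.

\begin{proof}
It suffices to treat large $n$.

\emph{Step 1: a tree in $\Gamma$.} By \cite[Lemma 2.4]{Gou14}, there is $r_0$ such that for all $x,y\in\Gamma$ some $f$ with $|f|\le r_0$ satisfies $|xfy|\ge|x|+|y|$. Fix an integer $k_0>2r_0+2\delta$. Partition the sphere of radius $n$ according to the first $k_0$ and last $k_0$ letters of a chosen geodesic word, and let $\cA_0$ be a class of maximal $\tau$-weight.

Take $x_*\in\cA_0$ and $f$ with $|f|\le r_0$ and $|x_*fx_*|\ge2n$. Then $(x_*^{-1}|fx_*)\le r_0/2$. For $x,y\in\cA_0$ we have $(x^{-1}|x_*^{-1})\ge k_0$ and $(fy|fx_*)\ge k_0-r_0$. Two applications of \eqref{eq:hyp} give $(x^{-1}|fy)\le r_0/2+2\delta$, and hence $|xfyf|\ge2n-3r_0-4\delta$. With $r=3r_0+2\delta$, this implies
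\begin{equation}\label{eq:noback}
(a^{-1}|b)\le r\qquad(a,b\in\cA_0f).
\end{equation}
Split $\cA_0f$ into a bounded number of sets whose points have mutual distances greater than $4r_0+2r+6\delta$. Let $\cA$ be one of maximal $\tau$-weight. Then
\begin{equation}\label{eq:sep}
(a|b)<n-r_0-r-3\delta\qquad(a,b\in\cA,\ a\ne b).
\end{equation}
Harris' inequality gives $\tau(xf)\ge p^{r_0}\tau(x)$. Hence, for some $c_1>0$ independent of $n$,
\begin{equation}\label{eq:weight}
\sum_{a\in\cA}\tau(a)\ge c_1\sum_{|x|=n}\tau(x).
\end{equation}

We use the same letter for a word over $\cA$ and for its value in $\Gamma$. We claim that every word $u=au'$ with first letter $a$ satisfies
\begin{equation}\label{eq:chain}
(a^{-1}|u')\le r+\delta,\quad\text{and hence}\quad(a|u)\ge n-r_0-r-\delta\quad\text{and}\quad|u|\ge|u'|+1.
\end{equation}
This is clear if $u'$ is empty. Otherwise let $b$ be the first letter of $u'$. By induction, $(b|u')\ge n-r_0-r-\delta>r+\delta$. Then \eqref{eq:hyp} and \eqref{eq:noback} give the claim.

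By \eqref{eq:hyp}, \eqref{eq:sep} and \eqref{eq:chain}, two words with different first letters have Gromov product at most $n$. It follows that any two words satisfy
\begin{equation}\label{eq:proper}
d(w,w')\ge d_{\rm tree}(w,w')-2n,
\end{equation}
where $d_{\rm tree}$ is the distance in the tree of words. The prefixes of an infinite word $w$ form a quasi-geodesic, so they converge to a point $\iota(w)\in\partial X$. Put $n_1=n+r_0$. If the common prefix of $w,w'\in\cA^\N$ has $j(w,w')$ letters, then
\begin{equation}\label{eq:holder}
\rho(\iota(w),\iota(w'))\ge e^{-n_1(j(w,w')+1)}.
\end{equation}

\emph{Step 2: percolation on the tree.} For $a\in\cA$, let $E_a$ be the event that an open path inside $B_X(1,L)$ joins $1$ to $a$. Choose $L\in\N$ so large that $q_a:=\mu_p(E_a)\ge\tau(a)/2$ for all $a\in\cA$, and put $m=\sum_aq_a$. By \eqref{eq:weight}, it is enough to prove that $m\le e^{D_pn_1}$. We may assume that $m>1$.

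For a word $w=a_1\cdots a_k$, let $E_w=\bigcap_{i=1}^ka_1\cdots a_{i-1}E_{a_i}$ and $q_w=\prod_iq_{a_i}$. These events are increasing. So $\mu_p(E_{w_0u})\ge\mu_p(E_{w_0})\mu_p(E_u)$ and $\mu_p(E_w)\ge q_w$.

Let $w=w_0u$ and $w'=w_0u'$, where $w_0$ is the common prefix, and let $j_0=2L+2n+1$. Discard the first $j_0$ conditions from each of the events $w_0E_u$ and $w_0E_{u'}$. By \eqref{eq:proper}, the two remaining events and $E_{w_0}$ depend on pairwise disjoint sets of edges. By Harris' inequality, discarding conditions has multiplied each of the two probabilities by at most $(\min_aq_a)^{-j_0}$. With $A_4=(\min_aq_a)^{-2j_0}$, we obtain
\begin{equation}\label{eq:quasi}
\mu_p(E_w\cap E_{w'})\le A_4\,\mu_p(E_{w_0})\mu_p(E_u)\mu_p(E_{u'})\le A_4\,\frac{\mu_p(E_w)\mu_p(E_{w'})}{q_{w_0}} .
\end{equation}

Let $\vartheta$ be the product measure on $\cA^\N$ with marginals $(q_a/m)_{a\in\cA}$; it has no atoms. Writing $[w]$ for cylinders, define random measures
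\[
\vartheta_k=\sum_{w\in\cA^k}\frac{\one_{E_w}}{\mu_p(E_w)}\,\vartheta|_{[w]} .
\]
Their expected mass is one. Let $0<t<(\log m)/n_1$. By \eqref{eq:quasi},
\[
\E_{\mu_p}\iint e^{tn_1j(w,w')}\,d\vartheta_k\,d\vartheta_k\le A_4\sum_{j\ge0}e^{tn_1j}\sum_{w_0\in\cA^j}\frac{\vartheta([w_0])^2}{q_{w_0}}=A_4\sum_{j\ge0}\Bigl(\frac{e^{tn_1}}m\Bigr)^j<\infty .
\]
This energy dominates the squared mass. By the Paley--Zygmund and Markov inequalities, there is $A_5$ such that $\vartheta_k$ has mass at least $1/2$ and energy at most $A_5$ with probability bounded below, uniformly in $k$. With positive probability this happens for infinitely many $k$.

A weak limit along such $k$ is a nonzero measure of finite energy. It is carried by the set $\mathcal Z$ of infinite words all of whose prefixes $w$ satisfy $E_w$. By Frostman's criterion, $\mathcal Z$ has dimension at least $t$ for the metric $e^{-n_1j(w,w')}$. Since $\iota(\mathcal Z)\subset\Lambda(C_\omega(1))$, \eqref{eq:holder} gives $D_p\ge t$. Letting $t\uparrow(\log m)/n_1$ finishes the proof.
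\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bernoulli}]
For $p_c<p<1$, Theorem \ref{thm:perc} applies to $\mu_p$ by \cite{LS99,BLS99}. The measure $\nu_\omega$ is carried by $\Lambda(C_\omega(1))$, so $D_p\ge h/l>0$. Summing the bound of Proposition \ref{prop:limitset} gives $\E_{\mu_p}[\#(C_\omega(1)\cap B_X(1,n))]=O(e^{D_pn})$. By \eqref{eq:superexp}, $D_p\ne h/l$.
\end{proof}

\section{Invariant Point Processes}

\subsection{Reinforcing a Delaunay edge}
In this section $X$ is a rank one symmetric space of noncompact type. Inserting points both creates and destroys Delaunay edges, so \eqref{eq:reinforce} calls for a construction.

An open ball is \emph{empty} if it contains no point of the configuration. Two points are adjacent exactly when they lie on the boundary of an empty ball, which we call a \emph{witness} of the edge. An edge is \emph{strict} if it has a witness whose closure contains no third point. We use two elementary facts.
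\begin{itemize}
\item[(a)] Let $B$ be an open ball and $y\in\partial B$. Move the center towards $y$, keeping $y$ on the boundary. Since geodesics do not branch, the closure of the new ball lies in $B\cup\{y\}$. Consequently, if $B$ is empty for $\omega$, $y\in\omega\cap\partial B$ and $x\in B$, then $xy$ is a strict edge of $\cG_{\omega\cup\{x\}}$.
\item[(b)] For $x\ne y$, the function $d(\cdot,x)-d(\cdot,y)$ has nonzero gradient on its zero set. So the bisector of $x$ and $y$ is a hypersurface across which this function changes sign. By the intermediate value theorem, a strict edge persists when finitely many points are moved slightly.
\end{itemize}

\begin{lemma}\label{lem:insert}
Let $\omega\subset X$ be an infinite locally finite set. Suppose that $\cG_\omega$ has finite degrees, and that so does $\cG_{\omega\cup\{x\}}$ for almost every $x$. Then for every edge $ab$ of $\cG_\omega$ there are $k\ge1$ and a nonempty open set $O\subset X^k$ such that $\cG_{\omega\cup\{z_1,\dots,z_k\}}$ reinforces $\cG_\omega$ at $(a,b)$ for all $(z_1,\dots,z_k)\in O$.
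\end{lemma}

\begin{proof}
\emph{Step 1: generic points.} Call $x\notin\omega$ \emph{generic} if $\cG_{\omega\cup\{x\}}$ has finitely many edges at $x$ and all of them are strict. Suppose that $xy$ is an edge of $\cG_{\omega\cup\{x\}}$. Balls are strictly convex, so every $x'$ strictly between $y$ and $x$ lies inside a witness of $xy$. By (a), $x'y$ is a strict edge of $\cG_{\omega\cup\{x'\}}$. Thus each ray from $y$ contains at most one point $x$ for which $xy$ is an edge that is not strict. Integrating in polar coordinates around each $y\in\omega$, we see that almost every point is generic.

\emph{Step 2: localization.} Choose a generic point $x$ inside a witness of $ab$, and let $Y$ be its set of neighbors in $\cG_{\omega\cup\{x\}}$. By (a), $a,b\in Y$.

Let $Y'$ be the set of $y\in\omega$ that lie on the boundary of an empty ball meeting $B_X(x,1)$. We claim that $Y'$ is finite. Fix a finite set of generic points that is $\frac12$-dense in $B_X(x,2)$. If the ball has radius at most $2$, then $y\in B_X(x,5)$. Otherwise it contains an open unit ball centered in $B_X(x,2)$, and so it contains one of the fixed generic points. By (a), $y$ is one of the finitely many neighbors of that point. This proves the claim.

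Fix one witness for each edge of $\cG_\omega$. By the claim, only finitely many of them meet $B_X(x,1)$. If the closure of a witness contains $x$, then both endpoints of its edge lie in $Y$. Hence there is $\epsilon\in(0,1)$ such that inserting a finite set $I\subset B_X(x,\epsilon)$ destroys only edges with both endpoints in $Y$. Every edge that it creates has both endpoints in the finite set $I\cup Y'$.

\emph{Step 3: parallel paths.} Let $L=8\#Y$. For $y\in Y$, consider the points equidistant from $x$ and $y$ and strictly farther from all other points of $\omega$. They form a nonempty open subset of the bisector. Choose $L$ distinct such points $c_{y,1},\dots,c_{y,L}$, and let $e_{y,i}$ be the unit vector at $x$ pointing to $c_{y,i}$. By (a), a point strictly between $x$ and $c_{y,i}$ is strictly closer to $x$ than to $\omega$. Therefore all the vectors $e_{y,i}$ are distinct. For small $t>0$, put
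\[
z_{y,i}=\exp_x(te_{y,i}),\qquad I_t=\{x\}\cup\{z_{y,i}:y\in Y,\ 1\le i\le L\}.
\]
We show that each $z=z_{y,i}$ is joined to both $x$ and $y$ by strict edges of $\cG_{\omega\cup I_t}$. For the edge $xz$, the ball with diameter $[x,z]$ is a suitable witness, by (a).

For the edge $zy$, let $e(c)$ be the unit vector at $x$ pointing to $c$. The first variation formula gives
\[
d(c,z_{y',i'})=d(c,x)-t\langle e(c),e_{y',i'}\rangle+O(t^2),
\]
uniformly for $c$ near $c_{y,i}$. So there is a ball $V$ around $c_{y,i}$ with the following property for all small $t$: each $c\in V$ has $z$ as its unique nearest point in $I_t$, and $y$ as its unique nearest point in $\omega$. The point $c_{y,i}$ is closer to $z$ than to $y$. By (b), some point of $V$ is strictly closer to $y$ than to $x$, and hence closer to $y$ than to $z$ when $t$ is small. Therefore some point of $V$ is equidistant from $y$ and $z$. It is the center of the required witness.

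Fix such a $t<\epsilon$, and regard $I_t$ as a point of $X^k$ with $k=1+L\#Y$. By (b), the edges $xz_{y,i}$ and $z_{y,i}y$ persist throughout an open neighborhood $O\subset B_X(x,\epsilon)^k$ of $I_t$. We keep the same names for the perturbed points.

\emph{Step 4: the energy.} Given $f$, put $\Sigma=\sum_{y\in Y}(f(x)-f(y))^2$. Each path $x,z_{y,i},y$ has energy at least $\frac12(f(x)-f(y))^2$, and these paths are edge-disjoint. So the new edges contribute at least $L\Sigma/2=4\#Y\,\Sigma$ to $\mathcal D(f)$. On the other hand,
\[
\sum_{\{y,y'\}\subset Y}(f(y)-f(y'))^2\le2\#Y\,\Sigma .
\]
The left side bounds both the energy of the destroyed edges and $(f(a)-f(b))^2$. Hence $\mathcal D(f)\ge2\#Y\,\Sigma\ge(f(a)-f(b))^2$.
\end{proof}

\subsection{Dimension drop for Delaunay graphs}

\begin{proof}[Proof of Theorem \ref{thm:pp}]
By Theorem \ref{thm:input} and Corollary \ref{cor:criterion}, it suffices to show that the law of the connected network $\cG_\omega$ is not rigid. Suppose that it is. Apply insertion tolerance repeatedly, together with Fubini's theorem. We find $\omega$ with $\cG_\omega\in\Omega_0$ such that, for every $k$,
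\[
\cG_{\omega\cup\{z_1,\dots,z_k\}}\in\Omega_0\qquad\text{for almost every }(z_1,\dots,z_k)\in X^k .
\]
The case $k=1$ shows that Lemma \ref{lem:insert} applies to $\omega$. Nonempty open sets have positive volume. So for each edge $ab$ of $\cG_\omega$, some network in $\Omega_0$ reinforces $\cG_\omega$ at $(a,b)$. By Proposition \ref{prop:modify}(i), $\nu_a=\nu_b$ for every edge of $\cG_\omega$. This contradicts Lemma \ref{lem:nonatomic}.
\end{proof}

\begin{thebibliography}{GMM18}
\bibitem[AM22]{AM22} M. Ab\'ert and S. Mellick, \emph{Point processes, cost, and the growth of rank in locally compact groups}, Israel J. Math. 251 (2022).
\bibitem[AC88]{AC88} P. Algoet and T. Cover, \emph{A sandwich proof of the Shannon--McMillan--Breiman theorem}, Ann. Probab. 16 (1988).
\bibitem[BF92]{BF92} T. Bedford and A. Fisher, \emph{Analogues of the Lebesgue density theorem for fractal sets of reals and integers}, Proc. London Math. Soc. 64 (1992).
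\bibitem[BLS99]{BLS99} I. Benjamini, R. Lyons and O. Schramm, \emph{Percolation perturbations in potential theory and random walks}, in Random Walks and Discrete Potential Theory, Cambridge Univ. Press, 1999.
\bibitem[BPP18]{BPP18} I. Benjamini, E. Paquette and J. Pfeffer, \emph{Anchored expansion, speed and the Poisson--Voronoi tessellation in symmetric spaces}, Ann. Probab. 46 (2018).
\bibitem[BS01]{BS01} I. Benjamini and O. Schramm, \emph{Percolation in the hyperbolic plane}, J. Amer. Math. Soc. 14 (2001).
\bibitem[BJ97]{BJ97} C. Bishop and P. Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. 179 (1997).
\bibitem[BHM11]{BHM11} S. Blach\`ere, P. Ha\"issinsky and P. Mathieu, \emph{Harmonic measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).
\bibitem[CLP17]{CLP17} M. Carrasco, P. Lessa and E. Paquette, \emph{A Furstenberg type formula for the speed of distance stationary sequences}, arXiv:1710.00733.
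\bibitem[Coo93]{Coo93} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).
\bibitem[Fur02]{Fur02} A. Furman, \emph{Coarse-geometric perspective on negatively curved manifolds and groups}, in Rigidity in Dynamics and Geometry, Springer, 2002.
\bibitem[Gou14]{Gou14} S. Gou\"ezel, \emph{Local limit theorem for symmetric random walks in Gromov-hyperbolic groups}, J. Amer. Math. Soc. 27 (2014).
\bibitem[GMM18]{GMM18} S. Gou\"ezel, F. Math\'eus and F. Maucourant, \emph{Entropy and drift in word hyperbolic groups}, Invent. Math. 211 (2018).
\bibitem[HS13]{HS13} A. Holroyd and T. Soo, \emph{Insertion and deletion tolerance of point processes}, Electron. J. Probab. 18 (2013).
\bibitem[HP24]{HP24} T. Hutchcroft and M. Pan, \emph{Dimension jump at the uniqueness threshold for percolation in $\infty+d$ dimensions}, arXiv:2412.15895.
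\bibitem[Kai00]{Kai00} V. Kaimanovich, \emph{The Poisson formula for groups with hyperbolic properties}, Ann. of Math. 152 (2000).
\bibitem[KT26]{KT26} P. Kosenko and G. Tiozzo, \emph{Singularity of harmonic measure for finitely supported random walks}, arXiv:2609.19115.
\bibitem[Lal01]{Lal01} S. Lalley, \emph{Percolation clusters in hyperbolic tessellations}, Geom. Funct. Anal. 11 (2001).
\bibitem[LPP95]{LPP95} R. Lyons, R. Pemantle and Y. Peres, \emph{Ergodic theory on Galton--Watson trees: speed of random walk and dimension of harmonic measure}, Ergodic Theory Dynam. Systems 15 (1995).
\bibitem[LP16]{LP16} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge Univ. Press, 2016.
\bibitem[LS99]{LS99} R. Lyons and O. Schramm, \emph{Indistinguishability of percolation clusters}, Ann. Probab. 27 (1999).
\bibitem[Paq18]{Paq18} E. Paquette, \emph{Distributional lattices on Riemannian symmetric spaces}, Contemp. Math. 719 (2018).
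\bibitem[Sak24]{Sak24} K. Sakamoto, \emph{Dimension formula for harmonic measures in invariant random graphs on Gromov hyperbolic spaces}, arXiv:2403.11406.
\bibitem[Sak26a]{Sak26a} K. Sakamoto, \emph{Continuity for random walks in hyperbolic percolation: drift, entropy, and dimension}, arXiv:2609.08519.
\bibitem[Sak26b]{Sak26b} K. Sakamoto, \emph{Singularity of harmonic measure on Poisson--Voronoi tessellations in hyperbolic spaces}, arXiv:2610.40067.
\bibitem[Sil74]{Sil74} M. Silverstein, \emph{Classification of stable symmetric Markov chains}, Indiana Univ. Math. J. 24 (1974).
\end{thebibliography}
\end{document}
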